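# Smooth fit and free boundary regularity for convex singular control in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1989 Soner and Shreve proved that the convex singular control problem for planar Brownian motion has a $C^2$ value function and a regular free boundary, and that the optimal control is an oblique reflection. We prove these three statements in every dimension. We allow any smooth uniformly convex gradient constraint, and we allow Lévy jumps, including jumps of infinite variation. Without jumps and with smooth data, the free boundary is $C^\infty$ and the value function is $C^{2,1}$, which is optimal. The key estimate is the sharp bound $D^2u\ge c\sqrt{1-|\nabla u|^2}\,I$, which we derive from a Modica-type inequality.

## 1. Introduction

A controller pushes a process in $\mathbb R^d$, $d\ge2$, with generator $\mathcal L$. She pays a convex running cost $h$ and a cost proportional to the size of the push. The Hamilton–Jacobi–Bellman equation is
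$$
\max\{qu-\mathcal Lu-h,\ H(\nabla u)\}=0\quad\text{in }\mathbb R^d. \tag{1.1}
$$
The model case is $\mathcal L=\Delta$ and $H(p)=\frac12(|p|^2-1)$. One expects three things: $u$ is $C^2$ (the *principle of smooth fit*), the region $\Omega=\{H(\nabla u)<0\}$ has a regular boundary, and the optimal control reflects the process at $\partial\Omega$.

### Previous results

The general theory of gradient constraints gives $C^{1,1}$ regularity, which is optimal without further structure [5, 20, 10, 9].

Soner and Shreve [19] proved all three statements in the model case for $d=2$. In the plane, the relations $D^2u\,\nabla u=0$ and $\Delta u=qu-h$ determine $D^2u$ on $\partial\Omega$. For $d\ge3$ they do not. In higher dimensions the following was known.

- Radially symmetric problems can be solved explicitly [3].
- Kruk [13] showed that the optimal control solves a *modified* Skorokhod problem, in which the process may jump along segments contained in $\partial\Omega$. His method bypasses the regularity of $\partial\Omega$. Dianetti and Ferrari [4] obtain a similar result for one-dimensional controls, and survey the problem.
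- For the ergodic problem, Hynd [8] constructed a convex $C^{1,1}$ solution.
- With finitely many control directions, regularity is known near points where only one constraint is active [18, 21]. The recent work of Chen and Qian [2] proves this for transaction costs, and also treats corners when $d=2$. These arguments use an obstacle problem for one fixed directional derivative, which is not available when the constraint is curved.

For multidimensional jump-diffusions on bounded domains, Moreno-Franco [16] and Kelbert and Moreno-Franco [11] obtained $W^{2,p}_{\rm loc}$ solutions, for finite Lévy measures and for jumps of finite variation respectively. The paper [11] leaves open the $C^1$ regularity of the free boundary, the construction of the optimal control, and the case of infinite variation.

### Results

Throughout, $H\in C^\infty(\mathbb R^d)$ satisfies $cI\le D^2H\le CI$ and $H(0)<0$. Put
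$$K=\{H\le0\},\qquad k(v)=\max_{p\in K}p\cdot v .$$
The operator is $\mathcal L=\Delta+\mathcal J$, where
$$
\mathcal J\varphi=m\cdot\nabla\varphi+\int R_z\varphi\,\nu(dz),\qquad R_z\varphi(x)=\varphi(x+z)-\varphi(x)-z\cdot\nabla\varphi(x).
$$
Here $m\in\mathbb R^d$, and $\nu$ is a measure on $\mathbb R^d\setminus\{0\}$ with
$$
\int(|z|^\sigma+|z|^2)\,\nu(dz)<\infty\quad\text{for some }\sigma\in(1,2). \tag{1.2}
$$
The measure $\nu$ may be zero, singular or asymmetric, and the jumps may have infinite variation. Any constant nondegenerate diffusion matrix reduces to this setting by a linear change of variables.

**Theorem A.** *Let $q\ge0$. Let $h\in C^2(\mathbb R^d)$ satisfy $D^2h>0$ everywhere and $h(x)/|x|\to\infty$ as $|x|\to\infty$. Let $u$ be convex and bounded below, with $D^2u\in L^\infty(\mathbb R^d)$, and suppose that (1.1) holds almost everywhere. Put $\Omega=\{H(\nabla u)<0\}$ and $b=DH(\nabla u)$. Then there are $\theta\in(0,1)$ and $c>0$ such that:*

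1. *$u\in C^{2,\theta}_{\rm loc}(\mathbb R^d)$.*
2. *$D^2u\ge c\sqrt{-H(\nabla u)}\,I$.*
3. *$\Omega$ is a bounded $C^{1,\theta}$ domain, and $b\cdot n\ge c$ on $\partial\Omega$, where $n$ is the outer unit normal. The map $\nabla u:\overline\Omega\to K$ is a homeomorphism.*
4. *Every $x\notin\Omega$ can be written uniquely as $x=y+tb(y)$ with $y\in\partial\Omega$ and $t\ge0$, and then $\nabla u(x)=\nabla u(y)$.*
5. *If $\nu=0$ and $h\in C^\infty$, then $\partial\Omega$ is $C^\infty$, and $u$ is $C^\infty$ up to $\partial\Omega$ from each side. Moreover $u\in C^{2,1}_{\rm loc}(\mathbb R^d)$, and $u$ is not $C^3$ near any point of $\partial\Omega$.*

The case $q=0$ covers the ergodic problem of [8] for costs with positive definite Hessian. With $y$ as in part 4, write $\pi(x)=y$, and put $\pi(x)=x$ for $x\in\Omega$.

Let $Z$ be the Lévy process with generator $\mathcal L$, with its usual augmented filtration. A *control* is an adapted càdlàg process $\xi$ of locally bounded variation with $\xi_{0-}=0$. Let $V_t$ be its variation on $[0,t]$, including the jump at time $0$, with increments measured by $k$. Put
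$$
X_t=x+Z_t-\xi_t,\qquad J(x,\xi)=\mathbb E\Big[\int_0^\infty e^{-qt}h(X_t)\,dt+\int_{[0,\infty)}e^{-qt}\,dV_t\Big].
$$

**Theorem B.** *Let $q>0$, and let $h\in C^2(\mathbb R^d)$ satisfy $h\ge0$ and $c_0I\le D^2h\le C_0I$ with $c_0>0$. Then $u=\inf_\xi J(\cdot,\xi)$ satisfies the hypotheses of Theorem A. For each $x$ there is a unique optimal control. It is the unique control for which, almost surely,*

- *(a) $X_t\in\overline\Omega$ for all $t\ge0$;*
- *(b) the continuous part of $\xi$ is $\int_0^t b(X_r)\,dL_r$, where $L$ is continuous, nondecreasing, and increases only when $X\in\partial\Omega$;*
- *(c) $X_t=\pi(X_{t-}+Z_t-Z_{t-})$ for all $t\ge0$, with $X_{0-}=x$ and $Z_{0-}=0$.*

In particular, if $\nu=0$, the optimal process is continuous after time $0$. It is an obliquely reflected Brownian motion, and the extra jumps allowed in [13] never occur.

To my knowledge, both theorems are new already in the model case for every $d\ge3$, and with jumps for every $d\ge2$. They answer the three questions of [11] in the convex, translation-invariant setting on $\mathbb R^d$.

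We do not treat the variable coefficients and bounded domains of [11]. In that generality smooth fit is false. For example, consider $\max\{u-u''-2,|u'|-1\}=0$ on $(-1,1)$ with zero boundary values, and let $a\in(0,1)$ solve $\coth a=1+a$. The solution equals $2-\cosh x/\sinh a$ for $|x|\le a$ and $1-|x|$ otherwise, so $u''$ jumps at $\pm a$.

### The idea

Consider the model case with smooth $h$, and put $w=\frac12(1-|\nabla u|^2)$. In $\Omega$,
$$\Delta w=\nabla u\cdot\nabla(h-qu)-|D^2u|^2 .$$
At the outset, the right side is not known to be continuous or positive near $\partial\Omega$. However, its Laplacian is bounded above. We show that this forces $\Delta\sqrt w\ge-C$.

Each pure second derivative of $u$ is a nonnegative strict supersolution in $\Omega$, so comparison gives $D^2u\ge c\sqrt w\,I$. The flow of $\nabla u$ therefore crosses the level sets of $\sqrt w$ at positive speed, and it carries interior regularity out to the free boundary. With jumps the same argument loses a power, which we recover in Sections 6 and 7.

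The use of the obstacle problem for $w$ and of the gradient flow goes back to [19]. The inequality for $\sqrt w$ is in the spirit of Modica's estimate [15] and its biharmonic analogues [17].

## 2. Preliminaries

Sections 2–7 assume the hypotheses of Theorem A. Constants $c,C>0$ may depend on the data and on $u$. Put $s=2-\sigma\in(0,1)$. By (1.2),
$$
\int_{|z|\le r}|z|^2\,d\nu\le Cr^s,\qquad \int_{|z|>r}|z|\,d\nu\le Cr^{s-1}. \tag{2.1}
$$
If $D^2\varphi$ is bounded, then $|R_z\varphi(x)-R_z\varphi(y)|\le C\min(|z|^2,|z||x-y|)$. Hence $\mathcal J\varphi\in C^s_{\rm loc}$.

We use the notation
$$
A=D^2u,\qquad Q=D^2H(\nabla u),\qquad N=\operatorname{tr}(AQA),\qquad \mu=\mathcal Lu-qu+h,
$$
$$
w=-H(\nabla u),\qquad \rho=\sqrt{2w},\qquad \delta=\operatorname{dist}(\cdot,\Omega^c).
$$
Thus $w\ge0$ is Lipschitz, $\nabla w=-Ab$, $\mu\ge0$ a.e., and $\mu=0$ a.e. in $\Omega$. Since $u$ is Lipschitz, $\mathcal Lu$ is bounded and $h$ is superlinear, the set $\Omega$ is bounded.

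### The flow

Let $\Phi_t$ be the flow of the bounded Lipschitz field $b$. If $x\notin\Omega$, then $\nabla u(x)$ is the unique maximizer of $p\mapsto p\cdot b(x)$ on $K$. By convexity, $t\mapsto b(x)\cdot\nabla u(x+tb(x))$ is nondecreasing. Therefore
$$
\nabla u(x+tb(x))=\nabla u(x),\qquad \Phi_tx=x+tb(x)\qquad(x\notin\Omega,\ t\ge0). \tag{2.2}
$$
In particular, $\Omega$ is invariant under the backward flow.

Convexity of $H$ gives $b\cdot\nabla u\ge-H(0)-w$. So $|b|\ge c$ wherever $w$ is small. Since $u$ is bounded below, the same inequality shows that
$$\tau(x)=\inf\{t\ge0:\Phi_{-t}x\in\Omega\}$$
is locally bounded. Define
$$\pi(x)=\Phi_{-\tau(x)}x=x-\tau(x)b(x)\in\overline\Omega .$$
Section 5 shows that this is the map $\pi$ of the introduction.

### Interior estimates

**Lemma 1.** *Let $r\le\operatorname{diam}\Omega$ and $\varphi\in C(\mathbb R^d)\cap C^2(B_r(x_0))$. Suppose that $|\varphi(x)|\le M(1+|x-x_0|/r)$ on $\mathbb R^d$ and $|\mathcal L\varphi|\le M/r^2$ in $B_r(x_0)$. Then*
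$$|\nabla\varphi(x_0)|\le CM/r,\qquad |\mathcal J\varphi(x_0)|\le CMr^{s-2}.$$

*Proof.* Put $f(y)=\varphi(x_0+ry)/M$. Then $\mathcal J\varphi=Mr^{-\sigma}\tilde{\mathcal J}f$, where $\tilde{\mathcal J}$ has drift $r^{\sigma-1}m$ and a Lévy measure with the same $\sigma$-th moment as $\nu$. Thus $|\Delta f|\le1+C|\tilde{\mathcal J}f|$ in $B_1$.

For $\frac12\le t<t'<1$, splitting the integral at $|z|=t'-t$ gives
$$
\|\tilde{\mathcal J}f\|_{L^\infty(B_t)}\le C(t'-t)^{-2}\big(1+\|f\|_{C^{1,\sigma-1}(B_{t'})}\big).
$$
Fix $\gamma\in(\sigma-1,1)$ and put $\Xi(t)=\|f\|_{C^{1,\gamma}(B_t)}$. The interior $C^{1,\gamma}$ estimate for $\Delta$, together with interpolation between $L^\infty$ and $C^{1,\gamma}$, gives
$$\Xi(t)\le\tfrac12\Xi(t')+C(t'-t)^{-C}.$$
The standard iteration over radii yields $\Xi(3/4)\le C$, and both bounds follow. ∎

Define $\Gamma=\int\Gamma_z\,\nu(dz)$, where
$$
\Gamma_z(x)=H(\nabla u(x+z))-H(\nabla u(x))-b(x)\cdot\big(\nabla u(x+z)-\nabla u(x)\big).
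$$
Then $0\le\Gamma_z\le C|z|^2$, and
$$
R_zw+\Gamma_z=-b\cdot R_z\nabla u. \tag{2.3}
$$
Differentiation gives
$$\nabla\Gamma_z(x)=\big(A(x+z)-A(x)\big)\big(b(x+z)-b(x)\big)+O\big(|\nabla u(x+z)-\nabla u(x)|^2\big).$$
Hence, for a.e. $x$,
$$
|\nabla\Gamma_z(x)|\le C|z|\big(|A(x+z)-A(x)|+\min(|z|,1)\big). \tag{2.4}
$$
In particular $\Gamma\in C^s(\mathbb R^d)$, by (2.1).

**Lemma 2.** *We have $u\in C^3(\Omega)\cap W^{4,p}_{\rm loc}(\Omega)$ for all $p<\infty$. In $\Omega$,*
$$
\Delta w=G,\qquad\text{where}\quad G:=b\cdot\nabla(h-qu)-N-\Gamma-\mathcal Jw. \tag{2.5}
$$
*Moreover, almost everywhere in $\Omega$,*
$$
|\nabla A|\le \frac C\delta,\qquad |\nabla\Gamma|\le C\delta^{s-1},\qquad \Delta N\ge-C\delta^{s-2},\qquad |\mathcal Lw|+\delta|\nabla\mathcal Lw|\le C. \tag{2.6}
$$

*Proof.* Since $\mathcal Ju\in C^s_{\rm loc}$, Schauder theory gives $u\in C^2(\Omega)$. Apply Lemma 1, with $r=\delta(x_0)/2$ and $M=C$, to second difference quotients of $u$, and let the step tend to zero. This gives $|\nabla A|\le C/\delta$ and $|\Delta A|\le C\delta^{s-2}$, and hence the stated regularity.

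In $\Omega$ we have $\Delta w=-N-b\cdot\nabla\Delta u$. Together with $\Delta u=qu-h-\mathcal Ju$ and (2.3), this gives (2.5).

The bound on $\nabla\Gamma$ follows from (2.4) and (2.1), splitting at $|z|=\delta/2$. The bounds on $\mathcal Lw=b\cdot\nabla(h-qu)-N-\Gamma$ follow. Finally, since $Q\ge cI$, the product rule gives
$$\Delta N\ge c|\nabla A|^2-C\big(1+|\nabla A|+|\Delta A|\big)\ge-C\delta^{s-2}.\qquad∎$$

## 3. The function $w$ is $C^{1,1}$

**Proposition 3.** *We have $w\in C^{1,1}(\mathbb R^d)$, and $|\nabla\mathcal Jw|\le C\delta^{s-1}$ in $\Omega$.*

*Proof.* **Step 1: a formula for $\mathcal J$.** The heat kernel $g_t$ satisfies
$$\|R_zg_t\|_p\le C\min\big(|z|^2/t,\ |z|/\sqrt t\big)\|g_t\|_p\le C|z|^\sigma t^{-\sigma/2}\|g_t\|_p .$$
Hence $\kappa=\int_0^\infty e^{-\lambda t}\mathcal Jg_t\,dt$ belongs to $L^1\cap L^{p_0}$ for some $p_0>1$. Fix $\lambda$ so large that $\|\kappa\|_1\le\frac14$. For Lipschitz $\varphi$ with compact support,
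$$
\mathcal J\varphi=\kappa*(\lambda\varphi-\Delta\varphi) \tag{3.1}
$$
in the sense of distributions.

**Step 2: an upper bound for $\Delta w$.** Let $H^*$ be the Legendre transform of $H$. For small $t>0$ put
$$
u^t(x)=\max_v\{u(x+tv)-tH^*(v)\},\qquad W_t=\frac{u-u^t}{t}.
$$
A maximizer satisfies $v=b(y)$ with $y=x+tv$, so maximizers are bounded. We have
$$u(x+tv)-u(x)\le tk(v)\le tH^*(v),\qquad 0\le u(x+tv)-u(x)-tv\cdot\nabla u(x)\le Ct^2|v|^2 .$$
It follows that
$$\max(0,w-Ct)\le W_t\le w.$$

The function $u^t$ is convex. It is also semiconcave, because $u(x+tv)-tH^*(v)-C|x|^2$ is jointly concave in $(x,v)$ for small $t$. So $W_t\in C^{1,1}$. Since $W_t$ vanishes on $\Omega^c$, we have $\Delta W_t=0$ a.e. there.

The Lipschitz map $y\mapsto y-tb(y)$ sends null sets to null sets. Hence, for a.e. $x\in\Omega$, the function $u^t$ is twice differentiable at $x$, the function $u$ is twice differentiable at $y$, and $\mu(y)\ge0$. Since $u^t-u(\cdot+tv)$ has a global minimum at $x$,
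$$\mathcal Lu^t(x)\ge\mathcal Lu(y)\ge(qu-h)(y)\ge\mathcal Lu(x)-Ct .$$
Therefore
$$
\Delta W_t\le(C+|\mathcal JW_t|)\mathbf 1_\Omega\quad\text{a.e.} \tag{3.2}
$$
Since $\int\Delta W_t=0$, (3.1) and (3.2) give
$$\|\Delta W_t\|_1=2\|(\Delta W_t)^+\|_1\le C+\tfrac12\|\Delta W_t\|_1 .$$
So $\Delta W_t$ is bounded in $L^1$, and $\Delta w$ is a finite measure. Approximating $\kappa$ in $L^1$ by test functions in (3.1), we see that $\mathcal JW_t\to\mathcal Jw$ in $L^1$. Thus (3.2) also holds for $w$, as an inequality of measures.

**Step 3: $\Delta w$ is bounded.** Let $\chi$ be smooth and convex, with $\chi=0$ near $0$ and $0\le\chi'\le1$. Then $\chi(w)\in C^2_c(\Omega)$, and (2.6) gives
$$\Delta\chi(w)\ge\chi'(w)\Delta w\ge-(C+|\mathcal Jw|)\mathbf 1_\Omega .$$
Let $\chi(t)\to t^+$ and combine with Step 2. We find that $\Delta w$ is a compactly supported $L^1$ function, and by (3.1),
$$|\Delta w|\le C+|\kappa|*|\Delta w| .$$
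Finitely many applications of Young's inequality give $\Delta w\in L^\infty$.

**Step 4: conclusion.** Since $w\ge0$ and $\Delta w$ is bounded, Harnack's inequality gives $w\le Cr^2$ on $B_r(y)$ for every $y\notin\Omega$. Gradient estimates then give $|\nabla w|\le C\delta$.

Apply Lemma 1 to first difference quotients of $w$, with $r=\delta(x_0)/2$ and $M=C\delta(x_0)$. Its hypotheses hold by the last bound and (2.6). We obtain $|D^2w|\le C$ and $|\nabla\mathcal Jw|\le C\delta^{s-1}$ in $\Omega$. Finally, $w\in W^{2,p}(\mathbb R^d)$ for $p<\infty$, and $D^2w=0$ a.e. on $\{w=0\}$. ∎

A nonnegative $C^{1,1}$ function on $\mathbb R^d$ satisfies $|\nabla w|^2\le Cw$. Also $\rho D^2\rho=D^2w-\nabla\rho\otimes\nabla\rho$. Hence $\rho$ is Lipschitz, and in $\Omega$
$$
\rho\le C\delta,\qquad |\nabla\rho|\le C,\qquad |D^2\rho|\le C/\rho. \tag{3.3}
$$

## 4. A Modica-type inequality and a lower bound for the Hessian

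Put $\alpha=s/2$.

**Proposition 4.** *In $\Omega$ we have $\Delta\rho\ge-C\rho^{\alpha-1}$. Equivalently,*
$$\frac{|\nabla w|^2}{2w}\le\Delta w+C\rho^\alpha .$$

*Proof.* Write $G=E-N$, where $E=b\cdot\nabla(h-qu)-\Gamma-\mathcal Jw$. By Sections 2 and 3, $E\in C^s_{\rm loc}(\mathbb R^d)$, and $|\nabla E|\le C\rho^{s-1}$ in $\Omega$.

We first smooth $E$ at scale $\rho$. Let $\omega_t$ be a standard mollifier. The derivatives of order $j\ge1$ of $(x,t)\mapsto E*\omega_t(x)$ are $O(t^{s-j})$. Put
$$\bar E(x)=(E*\omega_{\rho(x)})(x),\qquad \zeta=E-\bar E .$$
By (3.3),
$$
|\zeta|+\rho|\nabla\zeta|+\rho^2|D^2\bar E|\le C\rho^s. \tag{4.1}
$$

Let $P=|\nabla\rho|^2$ and $Y=P+N-\bar E$. The function $Y$ is bounded and belongs to $W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$. Since $G=\Delta w=P+\rho\Delta\rho$, we have
$$\rho\Delta\rho=\zeta-Y .$$
It therefore suffices to prove that $Y\le M\rho^\alpha$ for some $M$.

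Bochner's identity $\Delta P=2|D^2\rho|^2+2\nabla\rho\cdot\nabla\Delta\rho$ gives
$$
\rho^2\Delta P\ge\tfrac2d(Y-\zeta)^2+2\rho\nabla\rho\cdot\nabla(\zeta-Y)+2P(Y-\zeta).
$$
Define $\mathcal D\varphi=\operatorname{div}(\rho^2\nabla\varphi)$. By (2.6) and (3.3), $\rho^2\Delta N\ge-C\rho^s$. Using also (4.1) and the boundedness of $P$ and $Y$, we get
$$
\mathcal DY\ge\tfrac2dY^2+2PY-C\rho^s\quad\text{a.e. in }\Omega. \tag{4.2}
$$
Direct computation gives
$$
\mathcal D\rho^\alpha=\alpha\rho^\alpha\big((1+\alpha)P+\zeta-Y\big),\qquad \mathcal D\log\rho=\Delta w\ge-C.
$$
In particular, $\mathcal D\rho^\alpha\le\rho^\alpha(2P+|\zeta|)$ wherever $Y\ge0$.

Suppose that $Y-M\rho^\alpha>2\eta>0$ at some point. The function
$$\Theta=Y-M\rho^\alpha+\varepsilon\log\rho$$
tends to $-\infty$ at $\partial\Omega$. For small $\varepsilon>0$, it attains its maximum at a point of $\Omega$ near which $Y>M\rho^\alpha+\eta$. Near that point,
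$$
\begin{aligned}
\mathcal D\Theta&\ge\tfrac2dY^2+2P(Y-M\rho^\alpha)-Y|\zeta|-C\rho^s-C\varepsilon\\
&\ge\tfrac2d(M^2\rho^s+\eta^2)-C\rho^s-C\varepsilon,
\end{aligned}
$$
where $C$ is independent of $M$, $\eta$ and $\varepsilon$. If $M$ was chosen with $2M^2/d\ge C$, the right side is positive for small $\varepsilon$. This contradicts the strong maximum principle [7, Theorem 9.6]. ∎

**Lemma 5.** *Let $\psi\in C(\mathbb R^d)\cap C^2(\Omega)$ vanish on $\Omega^c$ and satisfy $\mathcal L\psi\ge-C$ in $\Omega$. Then $A\ge c\psi I$ in $\Omega$.*

*Proof.* For a unit vector $e$ put
$$v(x)=\varepsilon^{-2}\big(u(x+\varepsilon e)+u(x-\varepsilon e)-2u(x)\big)\ge0 .$$
Choose $c_1>0$ with $D^2h\ge c_1I$ on $\overline\Omega$. Then $(q-\mathcal L)v\ge c_1$ on $\{\delta>\varepsilon\}$. Choose $c>0$ with $c(q-\mathcal L)\psi<c_1$ in $\Omega$.

The function $c\psi-v$ cannot attain a positive global maximum in $\{\delta>\varepsilon\}$. Hence $c\psi-v\le c\sup_{\{\delta\le\varepsilon\}}\psi$. Let $\varepsilon\to0$. ∎

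For $1\le a\le2$ we have
$$
\mathcal J\rho^a\ge-C\rho^{a+s-2}\quad\text{in }\Omega. \tag{4.3}
$$
Indeed, (3.3) gives $|R_z\rho^a|\le C\rho^{a-2}|z|^2$ for $|z|\le c\rho$. For $|z|>c\rho$, nonnegativity of $\rho$ gives $R_z\rho^a\ge-C\rho^{a-1}|z|$. Now use (2.1).

Take $a=2-\alpha$. Proposition 4 gives $\Delta\rho^a\ge a\rho^{a-1}\Delta\rho\ge-C$, and (4.3) gives $\mathcal J\rho^a\ge-C$. By Lemma 5,
$$
A\ge c\rho^{2-\alpha}I\quad\text{in }\Omega. \tag{4.4}
$$
The next section needs only that this exponent is less than $2$.

## 5. Smooth fit

**The entrance time is Hölder continuous.** Along a backward trajectory in $\Omega$, (4.4) gives
$$\frac d{dt}\rho^\alpha(\Phi_{-t}x)=\alpha\rho^{\alpha-2}\,b\cdot Ab\ge c|b|^2 .$$
Recall that $|b|\ge c$ where $\rho$ is small. Integrating, and passing to $\overline\Omega$ by continuity, we get
$$
\rho(\Phi_{-t}x)\ge ct^{1/\alpha}\qquad(x\in\overline\Omega,\ 0\le t\le1). \tag{5.1}
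$$
So $\tau=0$ on $\overline\Omega$. By (2.2), if $y\in\partial\Omega$ and $x=y+tb(y)$ with $t\ge0$, then $\tau(x)=t$ and $\pi(x)=y$. This proves part 4 of Theorem A.

For $x,y$ in a bounded set and $0\le t\le1$, applying (5.1) at $\pi(x)$ gives
$$\rho(\Phi_{-\tau(x)-t}\,y)\ge ct^{1/\alpha}-C|x-y| .$$
Hence $\tau(y)\le\tau(x)+C|x-y|^\alpha$. Thus $\tau,\pi\in C^\alpha_{\rm loc}(\mathbb R^d)$.

**The Hessian is Hölder continuous in $\Omega$.** Differentiating $\nabla w=-Ab$ gives
$$
(b\cdot\nabla)A=-D^2w-AQA. \tag{5.2}
$$
This holds classically in $\Omega$. It also holds in distributions on $\mathbb R^d$, because $b$ is Lipschitz and $A$ is bounded. By Proposition 3, the right side is bounded.

Let $x,y\in\Omega$ with $r=|x-y|$ small, and put $t=r^{\alpha/2}$. The points $\Phi_{-t}x$ and $\Phi_{-t}y$ are within $Cr$ of each other. By (5.1) and (3.3), they are at distance at least $c\sqrt r$ from $\partial\Omega$. So (5.2) and (2.6) give
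$$|A(x)-A(y)|\le Ct+C\sqrt r\le Cr^{\theta},\qquad\theta:=\alpha/2 .$$
Let $\bar A\in C^\theta(\overline\Omega)$ be the continuous extension of $A|_\Omega$.

**The Hessian outside $\Omega$.** Mollify (5.2) and use Friedrichs' commutator lemma. This gives, for a.e. $(x,t)$,
$$A(x)-A(\Phi_{-t}x)=-\int_0^t(D^2w+AQA)(\Phi_{-r}x)\,dr .$$
The flow preserves null sets, $D^2w=0$ a.e. on $\Omega^c$, and $Q$ is constant on each ray (2.2). So, for a.e. $x\notin\Omega$, the matrix $A(x)$ is obtained by solving $\dot A=-AQA$ for time $\tau(x)$, starting from $\bar A(\pi(x))\ge0$. That is,
$$
A(x)=\bar A(\pi(x))\big(I+\tau(x)Q(x)\bar A(\pi(x))\big)^{-1}. \tag{5.3}
$$
The inverse exists because $Q\bar A$ has nonnegative eigenvalues. Formula (5.3) is trivially true in $\Omega$, and its right side belongs to $C^\theta_{\rm loc}(\mathbb R^d)$. This proves part 1 of Theorem A.

It follows that $\mu$ and the function $G$ of (2.5) are defined everywhere and belong to $C^\theta_{\rm loc}(\mathbb R^d)$. Moreover
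$$
w\ge0,\qquad \Delta w=G\,\mathbf 1_{\{w>0\}}\quad\text{in }\mathbb R^d. \tag{5.4}
$$

**Lemma 6.** *Let $y\in\partial\Omega$ and $x_t=y+tb(y)$ for $t\ge0$. Then $\frac d{dt}\mu(x_t)=G(x_t)$, and $t\mapsto G(x_t)-b(y)\cdot\nabla h(x_t)$ is nondecreasing. Consequently $G\ge0$ on $\Omega^c$, $\mu>0$ outside $\overline\Omega$, and $\mu\le CG^2$ on bounded sets.*

*Proof.* Along the ray, $\nabla u$, $b$ and $Q$ are constant, $Ab=-\nabla w=0$, and $\dot A=-AQA$. Hence
$$\frac d{dt}\Delta u=-N,\qquad \dot N=-2\operatorname{tr}\big((QA)^TA(QA)\big)\le0 .$$
By (2.3),
$$
\frac d{dt}\mathcal Ju(x_t)=\int b(y)\cdot\big(\nabla u(x_t+z)-\nabla u(y)\big)\,\nu(dz)=-(\Gamma+\mathcal Jw)(x_t).
$$
The integrand is $O(|z|^2)$ by (2.3) and Proposition 3, which justifies the differentiation. It is nondecreasing in $t$ because $u$ is convex. This proves the first two claims.

Since $\mu\ge0$ and $\mu(y)=0$, we have $G(y)\ge0$. Since $D^2h>0$, the function $G(x_t)$ is increasing, and $G(x_t)\ge G(y)+ct$ for bounded $t$. Thus $0<\mu(x_t)\le tG(x_t)\le CG(x_t)^2$ for bounded $t>0$. ∎

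## 6. Nondegeneracy

**Proposition 7.** *$G>0$ on $\partial\Omega$.*

*Proof.* Suppose not. After a translation, $0\in\partial\Omega$ and $G(0)=0$. We use the inequality $\mu\le CG^2$ to show that $G$ is differentiable at $0$, and then derive a contradiction.

Write $f\in T^\gamma$ if, for every $\beta<\gamma$, there is an affine function $\ell$ with $f-\ell=O(|x|^\beta)$ as $x\to0$. We know that $A,G\in T^\theta$, and that $\theta<s$.

**Claim.** *Suppose $A,G\in T^\gamma$ with $\theta\le\gamma\le1$. If $\gamma+\theta\le1$, then $A,G\in T^{\gamma+\theta}$. Otherwise $G$ is differentiable at $0$.*

Let $a\in(0,\gamma)$ be arbitrary, and write $r=|x|$. We will use the interpolation inequality
$$
[f]_{C^\varepsilon(B_r)}\le C\|f\|_{L^\infty(B_r)}^{1-\varepsilon/\theta}\,[f]_{C^\theta(B_r)}^{\varepsilon/\theta},\qquad0<\varepsilon<\theta. \tag{6.1}
$$

*(i) We have $|D^2w(x)|\le C|x|^a$ a.e.* It suffices to consider $x\in\Omega$ near $0$. Put $\delta=\delta(x)\le r$ and choose $\beta\in(a,\gamma)$. Then $|G|\le Cr^\beta$ on $B_{3r}$. The function $w$ vanishes somewhere on $\partial B_\delta(x)$. So (5.4) and Harnack's inequality in $B_{2\delta}(x)$ give $w\le Cr^\beta\delta^2$ on $B_\delta(x)$. The Schauder estimate in $B_\delta(x)$ and (6.1) give $|D^2w(x)|\le Cr^{\beta(1-\varepsilon/\theta)}$. Take $\varepsilon$ small.

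*(ii) We have $\mathcal Ju,\mathcal Jw\in T^{\gamma+s}$.* Let $\varphi$ be either $w$, or $u$ minus its second-order Taylor polynomial at $0$. Note that $\mathcal J$ maps quadratic polynomials to affine functions. In both cases $\varphi(0)=0$, $\nabla\varphi(0)=0$, and $|D^2\varphi(x)|\le C|x|^a$ on $\mathbb R^d$. Therefore
$$
R_z\varphi(x)-R_z\varphi(0)=
\begin{cases}
O(r^a|z|^2),&|z|\le r,\\
x\cdot\nabla\varphi(z)+O(r^{1+a}|z|),&|z|>r.
\end{cases}
$$
By (2.1),
$$\mathcal J\varphi(x)-\mathcal J\varphi(0)=x\cdot\int_{|z|>r}\nabla\varphi(z)\,\nu(dz)+O(r^{a+s}).$$
Now use $|\nabla\varphi(z)|\le C|z|^{1+a}$ and (1.2). If $a+s\le1$, the integral is $O(r^{a+s-1})$. If $a+s>1$, it differs by $O(r^{a+s-1})$ from the convergent integral over all $z$. This proves (ii).

*(iii) If $a+s\le1$, then $\Gamma(x)-\Gamma(0)=O(r^{a+s})$. If $a+s>1$, then $\Gamma$ is differentiable at $0$.* For $|y|,|z|\le r$, Taylor's formula gives
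$$\Gamma_z(y)=\tfrac12\,A(0)z\cdot Q(0)A(0)z+O(r^a|z|^2).$$
For $|y|\le r<|z|$, (2.4) gives $|\nabla\Gamma_z(y)|\le C|z|^{1+a}$. Hence, for all $z$,
$$|\Gamma_z(x)-\Gamma_z(0)|\le C\min\big(r^a|z|^2,\ r|z|^{1+a}\big).$$
In the first case, integrate this bound. In the second case $|z|^{1+a}$ is $\nu$-integrable and each $\Gamma_z$ is $C^1$, so dominated convergence applies.

*(iv) We have $A\in T^{\gamma+\theta}$.* By Lemma 6, $\mu=O(r^{2a})$ for every $a<\gamma$. Together with (ii), this gives
$$\Delta u=\mu+qu-h-\mathcal Ju\in T^{\gamma+\theta}.$$
Let $\beta\in(0,\gamma+\theta)$ with $\beta\ne1$, and choose an affine $\ell$ with $\Delta u-\ell=O(r^\beta)$. The pointwise Schauder estimate for the Laplacian [1] gives a polynomial $\Pi$ of degree at most three with $\Delta\Pi=\ell$ and $u-\Pi=O(r^{2+\beta})$. The interior Schauder estimate in $B_{2r}$ and (6.1) then give $A-D^2\Pi=O(r^{\beta(1-\varepsilon/\theta)})$. This proves (iv).

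In formula (2.5) for $G$, the first term is $C^1$, and $N$ is a smooth function of $\nabla u$ and $A$. So (ii)–(iv) prove the Claim.

After finitely many applications of the Claim, $G$ is differentiable at $0$. By Lemma 6, $b(0)\cdot\nabla G(0)>0$. Put $e=-\nabla G(0)/|\nabla G(0)|$, and consider the cone
$$\Sigma=\{x:\ x\cdot e\ge\eta|x|\}.$$
For small $\eta>0$, this cone carries a harmonic function that is positive in its interior, vanishes on its boundary, and is homogeneous of some degree $\lambda<2$.

For small $R$ we have $G<0$ on $(\Sigma\cap\overline{B_R})\setminus\{0\}$. Since $G\ge0$ on $\Omega^c$, this set lies in $\Omega$. So $w$ is positive and superharmonic there. Comparison with the harmonic function gives $w(te)\ge ct^\lambda$ for small $t>0$. This contradicts $w(x)\le C|x|^2$. ∎

## 7. The free boundary

### Proof of part 2

Put $\gamma=\alpha/2$. Near $\partial\Omega$, Propositions 4 and 7 give
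$$
\Delta\rho^{1+\gamma}=(1+\gamma)\rho^{\gamma-1}\big(\gamma G+(1-\gamma)\rho\Delta\rho\big)\ge c\rho^{\gamma-1}.
$$
By Proposition 4 and (4.3), $\mathcal L\rho+\mathcal J\rho^{1+\gamma}\ge-C\rho^{\alpha-1}$. Since $\gamma<\alpha$, it follows that $\mathcal L(\rho+\rho^{1+\gamma})\ge-C$ in $\Omega$. Lemma 5 gives $A\ge c\rho I$, which is part 2.

The power is sharp, because $b\cdot Ab=-b\cdot\nabla w\le C\rho$.

### Proof of part 3

In $\Omega$ near $\partial\Omega$ we now have
$$
-b\cdot\nabla\rho=\frac{b\cdot Ab}{\rho}\ge c. \tag{7.1}
$$
Following the flow forward gives $\delta\le C\rho$. Following it backward then gives
$$
\delta(\Phi_{-t}x)\ge c\,(\delta(x)+t)\qquad(x\in\overline\Omega,\ 0\le t\le1). \tag{7.2}
$$

Let $y\in\partial\Omega$. Since $|\nabla\rho|\le C$, (7.1) shows that near $y$ the function $\rho$ is nonincreasing in every direction close to $b(y)$. So, near $y$, the set $\Omega^c$ is the epigraph of a Lipschitz function in the direction $b(y)$.

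We use Caffarelli's theorem on the obstacle problem, in the form for Hölder data given in [6, Theorem 1.1]. If $w\ge0$ solves $\Delta w=G\mathbf 1_{\{w>0\}}$ with $G$ positive and Hölder continuous, then each free boundary point is of one of two kinds:

- it is *regular*, and the free boundary near it is a $C^{1,\beta}$ hypersurface for some $\beta>0$;
- it is *singular*, and the blow-ups of $w$ at it are nonzero quadratic polynomials.

The theorem applies near $y$, by (5.4) and Proposition 7. Every blow-up at $y$ vanishes on an open cone, so $y$ is regular. By compactness, after decreasing $\theta$, we get $\partial\Omega\in C^{1,\theta}$. The Lipschitz graph property gives $b\cdot n>0$ on $\partial\Omega$.

Each $\partial_iw$ vanishes on $\partial\Omega$ and solves $\Delta\partial_iw=\partial_iG$ weakly in $\Omega$. By [7, Theorem 8.34], $w\in C^{2,\theta}(\overline\Omega)$.

Next we show that $\ker A(y)=\mathbb Rb(y)$ for $y\in\partial\Omega$. We know that $A(y)b(y)=0$. If the kernel were larger, it would contain a unit vector $e$ tangent to $\partial\Omega$. Since $\nabla w=0$ on $\partial\Omega$, the limit of $w_{ee}$ at $y$ from inside $\Omega$ is zero. Then (5.2) gives $u_{ee}(\Phi_{-t}y)=o(t)$. This contradicts part 2 and (7.1).

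Suppose that $\nabla u(x)=\nabla u(y)$ for distinct $x,y\in\overline\Omega$. By convexity, $\nabla u$ is constant on the segment between them, so $x-y$ lies in the kernels of $A(x)$ and $A(y)$. Both points therefore lie on $\partial\Omega$, and $x-y$ is parallel to $b(x)=b(y)$. This contradicts part 4. So $\nabla u$ is injective on $\overline\Omega$.

Finally, $\nabla u(\Omega)$ is nonempty and open, since $A>0$ in $\Omega$. It is relatively closed in $\operatorname{int}K$, since $\overline\Omega$ is compact and $\nabla u(\partial\Omega)\subset\partial K$. Hence $\nabla u(\Omega)=\operatorname{int}K$ and $\nabla u(\overline\Omega)=K$. This proves part 3.

### Proof of part 5

Let $\nu=0$ and $h\in C^\infty$. Then $G$ is a smooth function of $(x,\nabla u,A)$.

For noninteger $a>0$, let $\mathcal H^a$ be the class of $f\in C^\infty(\Omega)$ such that
$$|D^jf|\le C_j(1+\delta^{a-j})\quad\text{for all }j\ge0.$$
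This class is closed under products and under composition with smooth functions.

We prove by induction that $A,D^2w\in C^a(\overline\Omega)$ for $a=\theta,1+\theta,2+\theta,\dots$. The case $a=\theta$ is known. Assume the statement for some $a$.

Interior estimates for $(\mathcal L-q)A=-D^2h$, applied on balls $B_{\delta(x)/2}(x)$ after subtracting Taylor polynomials, give $A\in\mathcal H^a$. Hence $G\in\mathcal H^a$ and $Db=QA\in\mathcal H^a$. The same argument applied to $\Delta w=G$ gives $D^2w\in\mathcal H^a$.

Differentiate (5.2) $j=\lfloor a\rfloor+2$ times. The commutator terms have the form $D^{i-1}(Db)\,D^{j+1-i}A$ with $1\le i\le j$. Therefore
$$|(b\cdot\nabla)D^jA|\le C\delta^{a-j}=C\delta^{\theta-2}.$$
Integrating along the backward flow and using (7.2), we get
$$|D^jA(x)|\le C+C\int_0^1(\delta(x)+t)^{\theta-2}\,dt\le C\delta(x)^{\theta-1}.$$
Since $\Omega$ is a Lipschitz domain, this gives $A\in C^{a+1}(\overline\Omega)$. Hence $G\in C^{a+1}(\overline\Omega)$.

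We now use the theorem of Kinderlehrer and Nirenberg [12, Theorem 1]. It states that $\partial\Omega\in C^{a+2}$ provided that $\partial\Omega\in C^1$, $w\in C^2(\overline\Omega)$, $w=|\nabla w|=0$ on $\partial\Omega$, and $\Delta w$ is a $C^{a+1}$ function that is positive on $\partial\Omega$. These hypotheses hold. Boundary Schauder estimates for $\partial_iw$ then give $D^2w\in C^{a+1}(\overline\Omega)$, which completes the induction.

So $\partial\Omega$ and $u|_{\overline\Omega}$ are smooth. The map $(y,t)\mapsto y+tb(y)$ is a smooth bijection from $\partial\Omega\times[0,\infty)$ onto $\Omega^c$. Since $Ab=0$ on $\partial\Omega$, its differential is
$$(e,t')\mapsto(I+tQA)(e+t'b),$$
which is invertible because $b\cdot n>0$. By (2.2), $u$ is smooth on $\Omega^c$ up to the boundary.

Thus $A$ is continuous and smooth on each side of $\partial\Omega$, so it is locally Lipschitz. If $u$ were $C^3$ near a point of $\partial\Omega$, then $\Delta w$ would be continuous there. This contradicts (5.4) and Proposition 7. Theorem A is proved. ∎

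## 8. Proof of Theorem B

**The value function solves (1.1).** The zero control has finite cost, so $0\le u<\infty$. Since $J$ is jointly convex, $u$ is convex. For every control of finite cost,
$$J(x+y,\xi)+J(x-y,\xi)-2J(x,\xi)\le C_0|y|^2/q,$$
so $0\le D^2u\le(C_0/q)I$. An initial jump gives $u(x+v)\le u(x)+k(v)$, so $\nabla u\in K$.

We use the standard dynamic programming principle, at deterministic times only:
$$
u(x)=\inf_\xi\mathbb E\Big[\int_0^te^{-qr}h(X_r)\,dr+\int_{[0,t]}e^{-qr}\,dV_r+e^{-qt}u(X_t)\Big]. \tag{8.1}
$$
It follows from the independence of the increments of $Z$. No measurable selection is needed, because a jump of arbitrarily small cost moves the state onto a countable grid.

As $t\downarrow0$,
$$t^{-1}\big(u-e^{-qt}\mathbb Eu(\cdot+Z_t)\big)\to qu-\mathcal Lu$$
in distributions. Taking $\xi=0$ in (8.1) gives $qu-\mathcal Lu\le h$.

Now let $x$ range over a compact subset of $\Omega$. Choose $\eta>0$ so that $\nabla u(x+z)\in(1-\eta)K$ for $|z|\le\eta$. Let $F_t$ be the event $\{\sup_{r\le t}|Z_r|\le\eta\}$. For $r\le t$ we have $c|\xi_r|\le k(\xi_r)\le V_t$. Convexity and $h\ge0$ therefore give
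$$
u(X_t)\ge u(x+Z_t)-(1-\eta\mathbf 1_{F_t})V_t,\qquad h(X_r)\ge\mathbf 1_{F_t}\big(h(x+Z_r)-CV_t\big).
$$
So the expression in brackets in (8.1) is at least
$$
\mathbf 1_{F_t}\int_0^te^{-qr}h(x+Z_r)\,dr+e^{-qt}u(x+Z_t)+\mathbf 1_{F_t}V_t\,(\eta e^{-qt}-Ct).
$$
For small $t$ the last term is nonnegative, and the other terms do not depend on $\xi$. Since $\mathbb P(F_t)\to1$, we get $qu-\mathcal Lu\ge h$ in $\Omega$. Hence (1.1) holds a.e., and Theorem A applies.

**There is a unique optimal control.** This is the usual convexity argument; compare [14]. For controls $\xi,\xi'$ of finite cost, comparison with their average gives
$$
\frac{c_0}8\,\mathbb E\int_0^\infty e^{-qt}|\xi_t-\xi'_t|^2\,dt\le\frac{J(x,\xi)+J(x,\xi')}2-u(x).
$$
This proves uniqueness. It also shows that some minimizing sequence $\xi^n$ converges $dt\otimes\mathbb P$-almost everywhere.

We have $\int_{[0,\infty)}e^{-qt}\,dV^n_t=q\int_0^\infty e^{-qt}V^n_t\,dt$. By Fatou's lemma, $\liminf_nV^n_t$ is almost surely finite for all $t$. It bounds the variation of the limit along the convergence times in $[0,t]$. Taking right limits along these times defines a control $\xi$ with $\xi_t=\lim_n\xi^n_t$ and $V_t\le\liminf_nV^n_t$ for a.e. $t$. By Fatou's lemma again, $\xi$ is optimal.

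**A control is optimal if and only if (a)–(c) hold.** By Theorem A, $u\in C^2$, with bounded first and second derivatives. So Itô's formula applies to every control. Write $v_t=\xi_t-\xi_{t-}$, and note that $X_t+v_t=X_{t-}+Z_t-Z_{t-}$. We obtain
$$
e^{-qT}u(X_T)+\int_0^Te^{-qt}h(X_t)\,dt+\int_{[0,T]}e^{-qt}\,dV_t=u(x)+M_T+\int_{[0,T]}e^{-qt}\,d\Lambda_t. \tag{8.2}
$$
Here $M$ is a square-integrable martingale with $M_0=0$, and
$$
\Lambda_T=\int_0^T\mu(X_t)\,dt+\int_0^T\big(dV^c_t-\nabla u(X_t)\cdot d\xi^c_t\big)+\sum_{t\le T}\big(k(v_t)+u(X_t)-u(X_t+v_t)\big),
$$
where the superscript $c$ denotes the continuous part. Each of the three terms is nonnegative and nondecreasing.

If $\Lambda\equiv0$, then (8.2) and $u\ge0$ give $J(x,\xi)\le u(x)$, so $\xi$ is optimal. Conversely, let $\xi$ be optimal. Since $u\le C(1+h)$, we have $e^{-qT}\mathbb Eu(X_T)\to0$ along some sequence $T\to\infty$. Then (8.2) forces $\Lambda\equiv0$.

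It remains to identify the condition $\Lambda\equiv0$. For $p\in K$ and $v\ne0$, the equality $p\cdot v=k(v)$ holds exactly when $p\in\partial K$ and $v$ is a positive multiple of $DH(p)$.

- By Lemma 6, $\{\mu=0\}=\overline\Omega$. Since $X$ is right-continuous, the first term vanishes exactly when (a) holds.
- Given (a), the second term vanishes exactly when (b) holds.
- A summand of the third term with $v_t\ne0$ vanishes exactly when $\nabla u\cdot v_t=k(v_t)$ on the whole segment $[X_t,X_t+v_t]$. Given (a) and (2.2), this means that $X_t\in\partial\Omega$ and $v_t$ is a positive multiple of $b(X_t)$. By part 4 of Theorem A, this is (c).

Thus (a)–(c) characterize optimality. Since the optimal control exists and is unique, exactly one control satisfies (a)–(c). ∎
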